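# Hamilton cycles in random lifts of regular graphs and in the random d-process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random lift of any connected d-regular graph with d ≥ 3 is asymptotically almost surely Hamiltonian. This answers a question of Linial, which was open even for K₄. We also prove that the final graph of the random d-process is asymptotically almost surely Hamiltonian for every d ≥ 3. Both results follow from one theorem about configuration models with several blocks.

## 1. Introduction

Throughout, d ≥ 3 is fixed, and "a.a.s." means with probability tending to 1. Robinson and Wormald [12] proved that a uniformly random d-regular graph is a.a.s. Hamiltonian. We treat two other standard models.

**Random lifts.** A random N-lift of a loopless multigraph B replaces each vertex by N vertices and each edge by an independent uniform perfect matching [1]. Linial asked whether a random lift of a connected d-regular graph is a.a.s. Hamiltonian (see [9, Problem 2]). Greenhill, Janson and Ruciński [6] proposed the same statement for loopless multigraphs. The case B = K₄ is listed as open by Frieze [5, Problem 41].

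The best previous results we know cover the following base graphs:

- sufficiently large complete and complete bipartite graphs (Burgin, Chebolu, Cooper and Frieze [2]);
- graphs of minimum degree at least 5 containing two edge-disjoint Hamilton cycles with non-bipartite union (Łuczak, Witkowski and Witkowski [9]);
- the multigraph with two vertices and d parallel edges (see [6]).

The Hamiltonicity theorem for expanders [4] applies only when the degree and the expansion exceed a large constant.

**Theorem 1.** For every connected loopless d-regular multigraph B with d ≥ 3, a random N-lift of B is a.a.s. Hamiltonian as N → ∞.

**The d-process.** Start with n isolated vertices. Repeatedly join a uniformly random pair of non-adjacent vertices of degree less than d, until no such pair remains. This is random greedy matching with capacity d.

Ruciński and Wormald [13, 14] proved that the final graph is a.a.s. as regular as parity allows, and is a.a.s. connected. Telcs, Wormald and Zhou [16] treated Hamiltonicity for the 2-process. For d ≥ 3, Hamiltonicity would follow from Wormald's conjecture [17, Conjecture 6.3] that the final graph is contiguous to the uniform model. Harangi and Márton [7] recently refuted that conjecture for all d ≥ 31. We know of no earlier proof of Hamiltonicity for any d ≥ 3.

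**Theorem 2.** For every d ≥ 3, the final graph of the d-process is a.a.s. Hamiltonian, whatever the parity of dn.

The proofs also give the order of magnitude of the number of Hamilton cycles in both models; see (1) below.

**Method.** Noiry, Sentenac and Perchet [11] analyse greedy matching by revealing the random pairing together with the matching, and by aggregating the resulting families of counts into generating series. One step of our proof resembles this idea, and another (Lemma 10) adapts the aggregation.

- In Section 4 we reveal the pairing while following a 2-factor. A generating series for its paths gives the probability that it is a single cycle.
- In Section 6 we aggregate the degree counts of the d-process along the solution of their fluid equation. This controls the process almost to its end.

The obstacle for lifts has been the maximisation problem in the second moment (compare [6]). We solve it with an inequality for permanents.

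**Quoted results.** Besides textbook facts, we use three theorems.

**(CLL)** [3, Theorem 1.1]. A complex d × d matrix with columns f₁, …, f_d has |perm| ≤ d! d^{−d/2} ∏‖f_a‖₂. If d ≥ 3 and no column is zero, equality requires that the matrix have rank one and that each column have entries of constant modulus.

**(SSC)** Small subgraph conditioning [12], in the form of [8, Theorem 1 and Lemma 1]. Let λ_ℓ > 0 and δ_ℓ > −1 satisfy ∑λ_ℓδ_ℓ² < ∞. Let X_ℓ and Y be non-negative integer random variables depending on n. Suppose that:

1. the X_ℓ converge jointly to independent Poisson variables with means λ_ℓ;
2. E[Y ∏(X_ℓ)_{k_ℓ}]/EY → ∏(λ_ℓ(1+δ_ℓ))^{k_ℓ} for every finite sequence (k_ℓ), where (X)_k is the falling factorial;
3. EY²/(EY)² → exp(∑λ_ℓδ_ℓ²).

Then Y/EY converges in distribution to an almost surely positive, finite variable.

**(RW)** [13]. A.a.s. every vertex in the final graph of the d-process has degree d, except possibly one of degree d−1.

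## 2. The block model

Fix κ > 0 and a connected loopless multigraph B on {1, …, K} of minimum degree at least 3. Each edge of B gives two opposite arcs e and ē.

A *template* on n vertices consists of:

- a partition V₁, …, V_K of the vertices;
- a spanning forest F, each tree of which lies in one part;
- d − deg_F(v) half-edges, called *ports*, at each vertex v.

Each port in V_j has a *type*, which is an arc with tail j. The number m_e of ports of type e must equal m_ē. We assume:

- **(H1)** ∑_T |T|⁴ ≤ n/κ, where T ranges over the trees of F and |T| is the number of vertices.
- **(H2)** For any two distinct arcs with the same tail, at least κn vertices have ports of both types.
- **(H3)** If B is bipartite, then F has no edges.

If B is not bipartite, we also allow one *dead* port, which has no type and is never used.

For each edge of B, pair the ports of type e with those of type ē by an independent uniform bijection. These pairs and F form a random multigraph G. Let Y be its number of Hamilton cycles, and put

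$$\Lambda=\binom d2\,\frac2d\Big(1-\frac2d\Big)^{(d-2)/2},\qquad \rho=-\frac1{d-1}.$$

Let y_n = Λⁿ if B is bipartite, and y_n = Λⁿ/√n otherwise.

**Theorem 3.** For every sequence of templates with n → ∞, we have liminf P(G is simple) > 0. Moreover, for every ω = ω(n) → ∞, a.a.s.

$$y_n/\omega\le Y\le \omega\, y_n. \tag{1}$$

Theorem 1 is the case in which F has no edges and each vertex of V_j has one port for each arc leaving j.

**Conventions.** The *shape* of a tree is its isomorphism type, including the types of its ports. It suffices to prove Theorem 3 along a further subsequence of any given subsequence. So we assume that the number of trees of each shape, divided by n, converges. By (H1),

$$\max_T|T|=O(n^{1/4}),\qquad \sum_{|T|>L}|T|^3\le \frac{n}{\kappa L}.$$

Thus large trees make a uniformly small contribution to the normalised counts below, and those counts converge. By (H2), m_e = Θ(n).

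A *link* is an ordered pair (a,b) of distinct ports in one tree, together with the path between their vertices. Let ℓ(a,b) be the number of vertices on that path. A non-backtracking random walk entering a tree at a must leave at another port, possibly the dead one. Hence

$$\sum_{b\ne a}|\rho|^{\ell(a,b)}=1. \tag{2}$$

Define a symmetric matrix indexed by arcs:

$$S(z)_{ef}=\lim_{n\to\infty}\frac1{\sqrt{m_em_f}}\sum_{\text{links }(a,b)\text{ of types }(e,f)}z^{\ell(a,b)}.$$

By (2), ‖S(z)‖ ≤ (d−1)|z| when |z| ≤ |ρ|. Let J be the permutation matrix of e ↦ ē. Define λ_ℓ ≥ 0 by

$$\sum_\ell\lambda_\ell z^\ell=\sum_{k\ge1}\frac{\operatorname{tr}(S(z)J)^k}{2k}=-\tfrac12\log\det(I-S(z)J),\qquad |z|<|\rho|. \tag{3}$$

In particular ∑λ_ℓρ^{2ℓ} < ∞. Also λ₁ = 0, since B has no loops.

A cycle of G that uses k pairs consists of k vertex-disjoint links joined cyclically. Call a tuple of distinct cycles *separated* if all its links lie in different trees.

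**Lemma 4.** The numbers X_ℓ of ℓ-cycles in G converge jointly to independent Poisson variables with means λ_ℓ. The expected number of non-separated tuples of given lengths is O(1/n).

*Proof.* A bounded set of disjoint admissible pairs occurs with probability asymptotic to ∏1/m_e, the product being over its pairs.

If the cycles of a tuple are not vertex-disjoint, their union has more edges than vertices. If this union uses k pairs, deleting them leaves at most k−1 subtrees of F. Degrees are bounded, so the expected number of such unions is O(n^{k−1}n^{−k}). Vertex-disjoint tuples with two links in one tree also contribute O(1/n), because ∑|T|² = O(n).

A cycle with k links can be written as a sequence of links in 2k ways. Counting separated tuples using (3) therefore gives E∏(X_ℓ)_{k_ℓ} → ∏λ_ℓ^{k_ℓ}. ∎

In particular P(G is simple) → e^{−λ₂} > 0.

## 3. Counting 2-factors

Let Z be the number of 2-factors of G. We compute EZ^r for r = 1, 2.

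An ordered r-tuple of 2-factors H₁, …, H_r gives each edge and port a *colour* c ∈ {0,1}^r, where c_i = 1 indicates membership in H_i. Put

$$q=2^r,\qquad p(1)=2/d,\qquad p(0)=1-2/d,\qquad p(c)=\prod_i p(c_i).$$

A *colouring* of a tree T colours its edges and ports so that, for each i, each vertex meets exactly two of them with c_i = 1.

Let ν_T be the following law on colourings. Colour the edges and ports at a root uniformly. Then colour those at each subsequent vertex uniformly, given the colour of its parent edge. Thus

$$\nu_T(\sigma)=\binom d2^{-r|T|}\prod_{g\in E(T)}p(\sigma_g)^{-1}.$$

Under ν_T the r coordinates are independent. Along a link, each coordinate is a stationary Markov chain with marginal p and transition matrix P, where

$$P(1,1)=\frac1{d-1},\qquad P(0,1)=\frac2{d-1}.$$

The eigenvalues of P are 1 and ρ.

Given a vector x_a ∈ ℂ^q at each port a of T, define

$$\Phi_T=\Lambda^{-r|T|}\sum_\sigma\prod_a x_a(\sigma_a)=\mathbb E_{\nu_T}\prod_a\frac{x_a(\sigma_a)}{\sqrt{p(\sigma_a)}}. \tag{4}$$

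For θ ∈ (ℝ/2πℤ)^r, let u_θ be the unit vector with entries u_θ(c) = √p(c) · e^{iθ·c}.

**Lemma 5.** If all the x_a are unit vectors, then |Φ_T| ≤ 1. If equality holds, then for each vertex v there is a θ such that all ports at v carry multiples of u_θ.

*Proof.* First let T be a single vertex, and put f_a = x_a/√p.

For r = 1, apply (CLL) to the matrix whose column a contains f_a(1) twice and f_a(0) in the other d−2 rows. Its permanent is d!Φ_T, and its columns have norm √d. This gives both assertions.

For r = 2, let g_a(c) be the L²(p) norm of f_a(c,·). Condition on the first coordinates A = (A_a) of the colours. Applying the case r = 1 twice gives

$$|\Phi_T|\le \mathbb E_A\prod_a g_a(A_a)\le1.$$

Equality in the second inequality forces g_a ≡ 1. Equality in the first then gives

$$f_a(c,c')=\alpha_a(c)e^{i\theta(a,c)c'},\qquad |\alpha_a(c)|=1,$$

where θ(a,A_a) is independent of a for every A. For a ≠ b, both (A_a,A_b) = (1,1) and (1,0) occur. Hence all the θ(a,c) are equal. The case r = 1, applied to the α_a, finishes the single-vertex case.

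For a general tree, use induction and root it at v. Each branch at v defines a linear functional of a vector placed on its edge to v. By induction, this functional is represented by a vector of norm at most 1. Now Φ_T is the single-vertex form evaluated at these vectors and at the port vectors of v. Both assertions follow. ∎

**An integral formula.** Choose a set E⁺ containing one arc from each edge of B. For e ∈ E⁺, let the x_e be independent uniform unit vectors in ℂ^q, and let x_ē be the complex conjugate of x_e. Give each port the vector of its type. Give the dead port, if present, the coordinate vector of the zero colour. Put Φ(x) = ∏_T Φ_T.

Suppose two sets of size m have colour counts (k_c) and (k′_c). A uniform bijection between them preserves colours with probability

$$\mathbf 1_{k=k'}\frac{\prod_c k_c!}{m!}=\binom{m+q-1}{q-1}\,\mathbb E\prod_c x(c)^{k_c}\,\overline{x(c)}^{\,k'_c},$$

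by the standard moment formula for the complex sphere. Summing over colourings gives

$$\mathbb EZ^r=\Lambda^{rn}\prod_{e\in E^+}\binom{m_e+q-1}{q-1}\int\Phi(x)\,dx. \tag{5}$$

Multiplying an x_e by a phase does not change Φ. We therefore integrate over a product of complex projective spaces, with its invariant probability measure and metric.

Let Γ be the group of tuples (θ_j), with θ_j ∈ (ℝ/2πℤ)^r, such that θ_j = −θ_k whenever j and k are adjacent in B. It acts by x_e(c) ↦ e^{iθ_j·c}x_e(c), where j is the tail of e. This action preserves the measure. It also preserves Φ:

- If B is not bipartite, then Γ ≅ {0,π}^r. Each tree has an even number of ports with c_i = 1, so the signs cancel.
- If B is bipartite, then Γ is an r-dimensional torus. By (H3), each vertex contributes the phase e^{±2i(θ_1+…+θ_r)}, where θ_1, …, θ_r are the torus coordinates and the sign depends on its side. The two sides have equally many vertices, so the phases cancel.

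Let x* be the point with every x_e = u₀.

**Lemma 6.** There is a γ > 0 such that, for large n,

$$|\Phi(x)|\le\exp\big(-\gamma n\operatorname{dist}(x,\Gamma x^*)^2\big). \tag{6}$$

Moreover, for some constant a > 0,

$$\mathbb EZ\sim a\sqrt n\,y_n,\qquad \frac{\mathbb EZ^2}{(\mathbb EZ)^2}\to\exp\Big(\sum_\ell\lambda_\ell\rho^{2\ell}\Big). \tag{7}$$

*Proof.* **The maxima.** Consider distinct arcs e, f with a common tail. By (H1) and (H2), some shape of positive limiting density has a vertex with ports of both types. Choose one such shape for each pair e, f, and let Ψ be the product of |Φ_T| over the chosen shapes. By Lemma 5, |Φ| ≤ Ψ^{γ′n} for some γ′ > 0.

If Ψ(x) = 1, Lemma 5 shows that all x_e with tail j are multiples of one vector u_{θ_j}. Conjugation gives θ_j = −θ_k along the edges of B. Thus Ψ = 1 exactly on Γx*.

**Expansion at x\*.** Put s(c) = (c−p(1))/√(p(0)p(1)) for c ∈ {0,1}. The vectors

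$$b_\alpha(c)=\sqrt{p(c)}\prod_{i\in\alpha}s(c_i),\qquad \alpha\subseteq\{1,\dots,r\},$$

form a real orthonormal basis. Use local coordinates

$$x_e=\frac{b_\emptyset+\sum_{\alpha\ne\emptyset}y_e^\alpha b_\alpha}{\sqrt{1+|y_e|^2}},\qquad y_{\bar e}=\overline{y_e}.$$

Write y_a = y_e for a port a of type e. The function s has mean 0 and variance 1 under p, and Ps = ρs. So, for a tree without a dead port and for |T||y| small, (4) gives

$$\log\Phi_T=-\frac12\sum_{\alpha\neq\emptyset}\Big[\sum_a|y_a^\alpha|^2-\sum_{a\ne b}\rho^{|\alpha|\ell(a,b)}y_a^\alpha y_b^\alpha\Big]+O(|T|^3|y|^3). \tag{8}$$

If |α| = 2, then by (2) the real part of the bracket is at least (1−|ρ|)∑|y_a^α|². If |α| = 1, then by (2) it equals

$$\sum_{a<b}|\rho|^{\ell(a,b)}\Big|y_a^\alpha-(-1)^{\ell(a,b)}\overline{y_b^\alpha}\Big|^2 .$$

Consider a null direction of the Hessian of log Ψ. Its coordinates with |α| = 2 vanish. For |α| = 1 it satisfies $y_e^\alpha=-\overline{y_f^\alpha}$ whenever e ≠ f have a common tail. Every vertex of B has degree at least 3, so the real parts vanish. Hence y_e^α = it_j^α, where j is the tail of e, the t_j^α are real, and t_j^α = −t_k^α along edges.

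These are exactly the tangent directions of Γx*. Taylor's theorem, Γ-invariance and compactness now give (6).

**Laplace's method.** In these coordinates the measure on each projective space is

$$(q-1)!\,\pi^{1-q}(1+|y_e|^2)^{-q}\,dy_e.$$

Substitute y_e = ξ_e/√m_e. Together with its binomial factor in (5), this measure tends to π^{1−q}dξ_e.

For fixed ξ, the errors in (8) sum to o(1) by (H1). A tree with a dead port contributes p(0)^{r/2} + o(1). Apart from that factor, Φ converges to

$$\prod_{\alpha\ne\emptyset}g_{\rho^{|\alpha|}}(\xi^\alpha),\qquad g_z(\xi)=\exp\big(-\tfrac12\xi^{\mathsf T}(J-S(z))\xi\big),$$

where ξ is indexed by all arcs.

If B is not bipartite, the 2^r points of Γx* contribute equally, and (6) justifies dominated convergence.

If B is bipartite, fix e₀ ∈ E⁺ and first integrate over Γ. This restricts the integral to the transversal slice Im y_{e₀}^{\{i\}} = 0, for i = 1, …, r. At x*, the i-th angle moves Im y_{e₀}^{\{i\}} at speed √(p(0)p(1)) and does not move the other such coordinate. So this integration contributes the factor (2π√(p(0)p(1)m_{e₀}))^r, asymptotically. On the slice, (6) again justifies dominated convergence.

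In both cases the limiting integral factors over α. Each singleton α gives the same factor, whether r is 1 or 2. This factor is nonzero, being a Gaussian integral whose quadratic form has positive definite real part. This proves the formula for EZ.

It also shows that EZ²/(EZ)² tends to the factor for α = {1,2}, namely

$$\int g_{\rho^2}(\xi)\prod_{e\in E^+}\frac{d\xi_e}{\pi}=\det(I-S(\rho^2)J)^{-1/2}.$$

Now apply (3). ∎

## 4. The probability of a single cycle

Let P_r be the uniform law on tuples (pairing, H₁, …, H_r), where the H_i are 2-factors. Let σ be the induced colouring of F and its ports.

The *class* of a port is its pair (type, colour). Let m_{e,c} be the size of class (e,c). Given σ, the classes (e,c) and (ē,c) are paired by independent uniform bijections.

Fix an identification of each tree with its shape.

**Lemma 7.** Fix a shape T, a colouring σ₀ of it, and ε > 0. With P_r-probability 1−e^{−Ω(n)}, the number of trees of shape T coloured σ₀ is within εn of ν_T(σ₀) times the number of trees of that shape.

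*Proof.* Given a colouring σ of positive probability, set x_e(c) = √(m_{e,c}/m_e). The standard bound

$$\frac{\prod_c k_c!}{m!}\le(m+1)^q\prod_c(k_c/m)^{k_c}$$

and Lemma 6 give

$$\mathbb P_r(\sigma)\le n^{O(1)}\Lambda^{-rn}\prod_a x_a(\sigma_a).$$

There are n^{O(1)} possible values of x. For fixed x, the weights Λ^{−rn}∏x_a(σ_a), taken over all colourings, have total Φ(x). After normalisation they colour the trees independently.

The only point of Γx* with non-negative entries is x*. By (6), values of x outside any fixed neighbourhood of x* contribute e^{−Ω(n)}. Inside a small enough neighbourhood, a tree of shape T receives σ₀ with probability within ε/2 of ν_T(σ₀). Hoeffding's inequality finishes the proof. ∎

By a diagonal argument, there are sets of *typical* colourings with two properties. Their complements have P_r-probability O(n^{−k}) for every k. Along any sequence of typical colourings, all the errors in Lemma 7 are o(n). Fix such a sequence.

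We have m_{e,c} ∼ m_e p(c). Among links of given length ℓ and given end types, the asymptotic share with colour sequence c₀, …, c_ℓ is

$$p(c_0)\prod_{h=1}^{\ell}P^{\otimes r}(c_{h-1},c_h).$$

A specified pair of colour c has probability asymptotic to 1/(m_e p(c)). Around a cycle, the factors p(c) cancel.

The proof of Lemma 4 therefore applies to coloured cycles. It gives Poisson limits, with convergence of joint factorial moments, and the following means.

| r | ℓ-cycles counted | limiting mean |
|---|---|---|
| 1 | all cycles | λ_ℓ(1+ρ^ℓ) |
| 1 or 2 | cycles contained in a given H_i | μ_{r,ℓ} := λ_ℓ(d−1)^{−ℓ}(1+ρ^ℓ)^{r−1} |
| 2 | cycles contained in both H₁ and H₂ | λ_ℓρ^{2ℓ} |

**Lemma 8.** The limit

$$D_r=\lim_{z\uparrow1}(1-z)^{-1/2}\exp\Big(-\sum_\ell\mu_{r,\ell}z^\ell\Big)$$

exists and lies in (0,∞). Uniformly over typical σ,

$$\mathbb P_1(H_1\text{ is a Hamilton cycle}\mid\sigma)\sim D_1\sqrt{\frac{\pi}{4n}}, \tag{9}$$

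$$\mathbb P_2(H_1,H_2\text{ are Hamilton cycles}\mid\sigma)\sim D_2^2\,\frac{\pi}{4n}\exp\Big(\sum_\ell\lambda_\ell\rho^{2\ell}\Big). \tag{10}$$

Formula (9) remains valid, uniformly, after conditioning on a bounded number of pairs that do not complete a cycle of H₁.

*Proof.* **Step 1: a generating series for paths.** Fix i. Inside F, the factor H_i consists of links, which we call *segments*. Up to orientation, every vertex lies on exactly one segment.

Take as states the classes w = (e,c) with c_i = 1, and write w̄ = (ē,c). Define

$$R(z)_{ww'}=\lim\frac1{m_w}\sum z^{\ell(a,b)},$$

where the sum is over segments from a port a of class w to a port b of the class opposite to w′.

The matrix R(1) is stochastic. It describes the following walk: enter a segment, traverse it, and reveal the partner of the exit port. Counting segments by their exit ports shows that the limiting class proportions are stationary. Counting cycles as in (3) gives

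$$\sum_\ell\mu_{r,\ell}z^\ell=-\tfrac12\log\det(I-R(z)),\qquad 0\le z<1. \tag{11}$$

We claim that R(1) is irreducible. The non-backtracking walk on the arcs of B is doubly stochastic, so its strong components are its weak components. At a vertex of degree at least 3, all incoming and outgoing arcs lie in one weak component. Since B is connected, this walk is irreducible. By (H2) and typicality, $(e,c)\to(\bar f,c')$ has positive probability whenever e ≠ f have a common tail and one of c, c′ is the all-ones colour. Passing through that colour proves the claim.

Fix an arc e₀. Let w₀ be the class of type e₀ whose colour has a 1 only in coordinate i. Call w₀ and w̄₀ the *terminal* classes for H_i, and put M = m_{w₀}.

Let R°(z) be R(z) with the terminal states deleted. By irreducibility, R°(1) has spectral radius less than 1. Let R̂(z) be the 2 × 2 generating matrix of first returns to the terminal states. Taking a Schur complement gives

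$$\det(I-R(z))=\det(I-R^\circ(z))\det(I-\widehat R(z)).$$

The matrix R̂(1) is irreducible and has uniform stationary distribution. Hence

$$\widehat R(1)=\begin{pmatrix}1-\beta&\beta\\ \beta&1-\beta\end{pmatrix}\quad\text{for some }\beta>0.$$

Start the chain with mass M at each terminal state, and stop at the first return. By the excursion formula for stationary measures, the total mass of steps taken from state w is asymptotic to m_w. The oriented segments have total length 2n. Thus the four entries of the derivative R̂′(1) sum to 2 lim(n/M), and

$$\det(I-\widehat R(z))\sim 2\beta(1-z)\lim(n/M)\qquad(z\uparrow1).$$

With (11), this proves that D_r exists and that

$$D_r^2=2\beta\,\det(I-R^\circ(1))\,\lim(n/M). \tag{12}$$

**Step 2: reveal the non-terminal pairs.** Reveal all pairs except those that are terminal for some H_i. When r = 2, the terminal pairs of either factor are not used by the other.

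Let 𝓔 be the event that no cycle of any H_i has been completed. We claim

$$\mathbb P_r(\mathcal E\mid\sigma)\to\prod_{i=1}^r\det(I-R_i^\circ(1))^{1/2}\cdot\exp\Big((r-1)\sum_\ell\lambda_\ell\rho^{2\ell}\Big). \tag{13}$$

The limiting means of the terminal-free cycles of H_i sum to −½ log det(I−R°_i(1)). A cycle common to H₁ and H₂ is automatically terminal-free, and is counted in both sums. So the Poisson limits above give (13), provided long cycles are negligible.

To check this, use the finite-n version of R°(1). For large n its k-th power has norm O(ζ^k), with a fixed ζ < 1. For k ≤ n^{1/3}, the probability of k specified pairs is (1+o(1))∏1/m_w, uniformly. Consequently:

- the expected number of terminal-free cycles with k ≤ n^{1/3} segments is O(ζ^k);
- a cycle with more segments contains a terminal-free chain of ⌊n^{1/3}⌋ segments, and the expected number of these is O(nζ^{n^{1/3}});
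- for fixed k, cycles using a segment of length greater than L have expected number O(1/L), since there are O(n/L) such segments.

This proves (13).

The revealed part of H_i has M paths, with ends in w₀ ∪ w̄₀. Let A be the number with both ends in w₀. The same number have both ends in w̄₀. Call the remaining paths *mixed*.

Choose two independent uniform ports of w₀ and follow their paths, revealing pairs only when needed. For any fixed number of steps, the two walks converge to independent copies of the chain R(1). That chain returns to the terminal states almost surely. Chebyshev's inequality therefore gives

$$2A/M\to\beta\quad\text{in probability}. \tag{14}$$

**Step 3: reveal the terminal pairs.** Let f(A,M) be the probability that a uniform bijection joins these M paths into one cycle.

If there is a mixed path and M ≥ 2, reveal the partner of one of its ends. Either the path closes up, or it is absorbed without changing A. So f(A,M) = (1−1/M)f(A,M−1).

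If there is no mixed path, any pair creates one. So f(A,2A) = f(A−1,2A−1). Together with f(0,1) = 1, these recursions give

$$f(A,M)=\frac{4^A}{M\binom{2A}{A}}.$$

Thus √n f(A,M) is bounded. By (14) and Stirling's formula, f(A,M)/√(πβ/(2M)) → 1 in probability.

The terminal bijections for different i are independent. The probability in (9) or (10) is therefore E[1_𝓔 ∏_i f(A_i,M_i) | σ]. Bounded convergence, (12) and (13) prove both formulas.

Finally, take r = 1 and condition on a bounded number of pairs that complete no cycle of H₁. This removes O(1) ports and merges O(1) segments, of total length o(n). None of the limits above changes. The argument applies to every sequence of typical colourings and such conditions, so the estimates are uniform. ∎

## 5. Proof of Theorem 3

We have

$$\mathbb EY^r=\mathbb EZ^r\cdot\mathbb P_r(\text{every }H_i\text{ is a Hamilton cycle}).$$

Atypical colourings are negligible here. By (7) and (9), EY/y_n tends to a positive constant.

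Put δ_ℓ = ρ^ℓ − |ρ|^ℓ. Since ∑λ_ℓρ^{2ℓ} converges, the definition of D_r gives

$$D_2/D_1=\exp\Big(-\sum_\ell\lambda_\ell|\rho|^\ell\rho^\ell\Big).$$

Therefore (7), (9) and (10) give

$$\frac{\mathbb EY^2}{(\mathbb EY)^2}\to\exp\Big(\sum_\ell\lambda_\ell\big(2\rho^{2\ell}-2|\rho|^\ell\rho^\ell\big)\Big)=\exp\Big(\sum_\ell\lambda_\ell\delta_\ell^2\Big)<\infty.$$

Next, E[Y∏(X_ℓ)_{k_ℓ}]/EY is the expected number of the corresponding tuples of cycles under P₁, given that H₁ is a Hamilton cycle. This event has probability of order n^{−1/2}. Hence atypical colourings contribute o(1). So do non-separated tuples, whose expected number before this conditioning is O(1/n).

A tuple containing a cycle of H₁ contributes nothing. For any other separated tuple, its pairs complete no cycle of H₁. By the last assertion of Lemma 8, conditioning on them changes the probability in (9) by a factor 1+o(1). The table in Section 4 now gives

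$$\frac{\mathbb E[Y\prod_\ell(X_\ell)_{k_\ell}]}{\mathbb EY}\to\prod_\ell\big(\lambda_\ell(1+\rho^\ell-|\rho|^\ell)\big)^{k_\ell}=\prod_\ell\big(\lambda_\ell(1+\delta_\ell)\big)^{k_\ell}.$$

Discard the indices with λ_ℓ = 0, including ℓ = 1. For ℓ ≥ 2 we have δ_ℓ ≥ −1/4. Thus (SSC) applies and gives (1). This proves Theorems 3 and 1. ∎

## 6. The d-process

We group the vertices by the time at which they reach degree d. This will exhibit the final graph as a mixture of block models, up to a bounded change of measure.

Call a vertex *unsaturated* if its degree is less than d. Let U_t be the number of such vertices at time t. Run the process in continuous time, adding each available pair at rate 1/U_t. The jump chain is the d-process. Each unsaturated vertex gains an edge at a rate between 1−d/U_t and 1. This is a continuous-time form of the balls-in-bins viewpoint of [15].

Fix constants τ ≥ 1 and K ≥ 4, and put η = τ/(K−1). For j < K, let V_j consist of the vertices that saturate during I_j = ((j−1)η, jη]. Let V_K contain all other vertices.

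Let F consist of the edges of the final graph that lie inside the parts. Cut every other edge into two ports, with types in the complete graph B on {1, …, K}. By (RW), a.a.s. at most one dead port is needed.

### 6.1 Conditional distribution

Let 𝒟 record:

- all saturation times;
- the edges of F and their times;
- for each edge between V_j and V_k with j < k, its time, its endpoint in V_j, and the index k;
- the number of neighbours of each vertex in each part.

These data determine F and the ports. The next proof compares trajectories, in the spirit of [10].

**Lemma 9.** Given 𝒟, any graph event has probability at most e^{dτ/2} times its probability under a uniform pairing of the ports conditioned to be simple.

*Proof.* For j < k, label the ports in V_j of type (j,k) by their recorded times. Any pairing then gives a multigraph with timed edges.

If this multigraph is simple, it is a possible trajectory with data 𝒟. Indeed, a vertex v ∈ V_k has all its edges to earlier parts at times at most (k−1)η. Its other edges keep their times. If v saturates, its last edge is later than (k−1)η, so it is one of these other edges. Thus all saturation times are unchanged. The vertices that never saturate keep their mutual edges, so the trajectory is terminal.

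Every trajectory with data 𝒟 arises in this way from the same number of pairings.

Let E_t be the number of edges between unsaturated vertices at time t. A trajectory with edge times t_i has density

$$\prod_i\frac1{U_{t_i-}}\cdot\exp\Big(-\int_0^\infty\frac{\binom{U_t}2-E_t}{U_t}\,dt\Big),$$

with 0/0 = 0. The data determine U_t for all t, and E_t for t ≥ τ. For t < τ we have 0 ≤ E_t/U_t ≤ d/2. So any two of these densities differ by a factor at most e^{dτ/2}. ∎

### 6.2 The degree profile

Let Q_k(t) = P(Poisson(t) < k), and write Q = Q_d. We use the elementary facts

$$e^{-s}Q(t)\le Q(t+s)\le Q(t)Q(s),\qquad Q_{d-1}(t)\le\frac dtQ(t),\qquad\int_0^\infty Q=d. \tag{15}$$

Below, C denotes constants depending only on d.

**Lemma 10.** For 1 ≤ k ≤ d and s ≥ 0, let N_k(s) be the number of vertices of degree less than k at time s. Then

$$\mathbb E\big(N_k(s)-nQ_k(s)\big)^2\le C\big(nQ_k(s)+1\big).$$

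*Proof.* For t ≤ s put h_t(i) = Q_{k−i}(s−t), which is zero for i ≥ k. Aggregate the degree counts as

$$M_t=\sum_v h_t(\deg_t v).$$

Then M₀ = nQ_k(s) and M_s = N_k(s). Also

$$0\le\partial_th_t(i)=h_t(i)-h_t(i+1)\le h_t(i)\le Q(s-t).$$

Each of the U_t unsaturated vertices gains an edge at a rate in [1−d/U_t, 1]. So the drift of M_t lies in [0, dQ(s−t)], and its integral is at most d².

The predictable quadratic variation grows at rate at most 2Q(s−t)M_t. Hence the martingale part has variance at most 2d(M₀+d²). ∎

Define t\* by nQ(t\*) = (log n)^{1.1}, so that t\* ∼ log n. By (15),

$$\frac1{nQ(t^*-s)}\le\frac{Q(s)}{(\log n)^{1.1}}\qquad(0\le s\le t^*). \tag{16}$$

Lemma 10, Chebyshev's inequality and (16) show that a.a.s. U_t ≥ 0.9nQ(t) at all non-negative times of the form t\*−i/2 with i ≥ 0 an integer. Since U_t decreases and 0.9e^{−1/2} > 1/2, the event

$$\mathcal G=\{U_t\ge nQ(t)/2\text{ for all }t\le t^*\}$$

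holds a.a.s. Lemma 10 and (15) also give, a.a.s.,

$$N_{d-1}(t^*)\le(\log n)^{0.2}. \tag{17}$$

### 6.3 Verifying the hypotheses

**Lemma 11.** For every ε > 0 there are τ, K and κ such that, with probability at least 1−ε−o(1), F is a forest and (H1) and (H2) hold.

*Proof.* All expected counts below include the indicator of 𝒢. In a graph of maximum degree at most d, if the longest path starting at v has ℓ vertices, then the component of v has at most d^ℓ vertices. Hence

$$\sum_{\text{components }T}|T|^4\le\sum_{\ell\ge1}d^{3\ell}\cdot\#\{\text{directed paths with }\ell\text{ vertices}\}. \tag{18}$$

**Step 1: the last part, up to time t\*.** Put L = ⌈log n⌉. Fix a potential path or cycle on a set S of ℓ ≤ L vertices.

While the bound in 𝒢 holds, each of its edges appears at rate at most 2/(nQ(t)). Each unsaturated v ∈ S gains an edge leaving S at rate at least

$$1-\frac{2(L+d)}{nQ(t)}.$$

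These bounds concern disjoint sets of transitions. By thinning and superposition, we can couple the process with independent Poisson processes of these rates, one for each specified edge and one for each v ∈ S. On 𝒢 and up to time t\*, the coupling has two properties:

- a specified edge can appear only at a point of its process;
- at each point of the process of v, if v is unsaturated, it gains an edge leaving S.

By (16), the total deficit of the vertex rate from 1 is o(1). So the process of v has fewer than k points by time t with probability at most 2Q_k(t).

We may thus bound the probability that the path or cycle lies in V_K at time t\* by integrating over its edge times. Each edge contributes 2dt/(nQ(t)). Put φ(s) = √Q(|s|), a bounded integrable function. By (15), the vertices contribute the following factors.

- An endpoint whose edge has time t contributes at most 2Q(t).
- A vertex of V_K with two specified edges, at times t and t′, has at most d−2 other edges. With m = max(t,t′,τ), it contributes at most
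$$2Q_{d-1}(m)\le\frac{2d}{m}\sqrt{Q(t)Q(t')}\,\varphi(t-t').$$
- An endpoint whose edge has time t, and which is still unsaturated at t\*, contributes at most
$$2Q_{d-1}(t^*)\le\frac{2d}{t^*}\sqrt{Q(t)Q(t^*)}\,\varphi(t^*-t).$$

Each edge receives a factor √Q(t) from each of its ends, which cancels its factor 1/Q(t). Integrating successively gives these bounds on expected counts in V_K at time t\*:

$$\begin{aligned}
\text{directed paths with }\ell\ge2\text{ vertices:}&\quad Cn\,(C/\tau)^{\ell-2},\\
\text{such paths with both ends unsaturated:}&\quad C\,\frac{nQ(t^*)}{(t^*)^2}\,(C/\tau)^{\ell-2},\\
\text{cycles with }\ell\ge3\text{ vertices:}&\quad (C/\tau)^{\ell-1}.
\end{aligned}$$

For the last bound, keep the factors 1/m at the two ends of one edge, bound one factor φ by 1, and use ∫₀^∞ max(t,τ)^{−2}dt = 2/τ.

Choose τ so large that C/τ ≤ d^{−4} and the cycle bounds sum to at most ε/4. A.a.s. there is no path with L vertices. The graph on V_K at time t\* is therefore a forest with probability at least 1−ε/4−o(1). By (18) and Markov's inequality, it has ∑|T|⁴ = O(n) with probability at least 1−ε/4−o(1).

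Finally, nQ(t\*)/(t\*)² → 0. So a.a.s. its unsaturated vertices lie in distinct components.

**Step 2: after time t\*.** This step is a variant of the survival estimate in [15]. Let Δ = ∑_v(d−deg v). It decreases by 2 at each step and satisfies Δ/d ≤ U ≤ Δ. On 𝒢, its value at t\* satisfies Δ₀ ≥ (log n)^{1.1}/2.

Fix two unsaturated vertices x and y. While both remain unsaturated and Δ ≥ d(4d+2), the next edge meets {x,y} with probability at least

$$\frac{2(U-d)-1}{U^2/2}\ge\frac3\Delta.$$

In this range (1−3/(2Δ))(1−2/Δ)^{−1/2} ≤ 1. Therefore

$$2^{\,2d-\deg x-\deg y}\,\Delta^{-1/2}\,\mathbf 1\{x,y\text{ unsaturated}\}$$

is a supermartingale until Δ < d(4d+2).

It follows that both vertices are unsaturated when the total deficit is Δ with probability at most C(Δ/Δ₀)^{1/2}. For the bounded values of Δ this follows by monotonicity, after increasing C. At that step, xy is chosen with conditional probability at most C/Δ². Summing over Δ, the probability that xy is ever added is O(Δ₀^{−1/2}) = O((log n)^{−0.55}).

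By (17), a.a.s. no later edge joins two vertices that both had degree at most d−2 at time t\*. The later edges then form vertex-disjoint stars, whose vertices lie in distinct earlier components. They create no cycle in V_K, and they increase ∑|T|⁴ by a factor of at most (d+1)³.

**Step 3: the other parts.** Put b = 2/Q(τ). On 𝒢, up to time τ, we can couple the process so that edges appear only at points of independent Poisson processes of rate b/n, one for each pair of vertices.

Fix j < K and a potential path or cycle on ℓ vertices. Each of its edges has a point in [0,τ] with probability at most bτ/n. Condition on all these events.

If all ℓ vertices lie in V_j, each gains an edge during I_j. So at least k = ⌈ℓ/2⌉ pairs meeting these vertices have a point in I_j. Under the conditioning, different pairs remain independent. The expected number of such pairs is at most ℓη(2/τ+b) ≤ 2bℓη. Hence there are at least k of them with probability at most

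$$(2b\ell\eta)^k/k!\le(4eb\eta)^k.$$

The expected numbers of directed paths and of cycles with ℓ vertices in V_j are thus at most

$$n(b\tau)^{\ell-1}(4eb\eta)^{\lceil\ell/2\rceil}\qquad\text{and}\qquad(b\tau)^\ell(4eb\eta)^{\lceil\ell/2\rceil},$$

respectively.

Keep τ fixed and take K large. The cycle bounds, summed over ℓ ≥ 3 and over the τ/η parts, total O(η). We make this less than ε/4. For small η, (18) also gives E∑|T|⁴ = O(n) for these parts. Markov's inequality costs a further ε/4.

Thus, for small enough κ, F is a forest satisfying (H1) with probability at least 1−ε−o(1).

**Step 4: (H2).** Choose a small constant s ∈ (0,η). By Lemma 10, at time s there are a.a.s. Θ(ns²) vertices of degree 2 and O(ns³) vertices of higher degree. For s small enough, there are therefore Ω(n) vertex-disjoint paths x–v–y whose vertices all have degree at most 2. These vertices are unsaturated.

Condition on the history up to time s. Outside a set of histories of probability o(1), the conditional probability of 𝒢 is 1−o(1).

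Consider any six vertices. Up to time τ, while the bound in 𝒢 holds, each unsaturated one gains an edge to the rest of the graph at rate 1−O(1/n). Edges among the six appear at rate O(1/n). So, up to a uniform error o(1) in total variation, their degrees evolve as independent rate-one Poisson processes stopped at d.

Fix distinct j, k, l. Each of our paths satisfies (x,v,y) ∈ V_k × V_j × V_l with probability bounded below. These events have pairwise covariances o(1). By Chebyshev's inequality, a.a.s. Ω(n) of them occur. This is (H2), after decreasing κ if necessary. ∎

### 6.4 Proof of Theorem 2

Fix ε > 0 and take τ, K and κ from Lemma 11. Since K ≥ 4, the complete graph B is non-bipartite and has minimum degree at least 3. By Lemma 11 and (RW), with probability at least 1−ε−o(1) the data 𝒟 define a template satisfying (H1)–(H3).

Theorem 3 holds for every sequence of such templates, so it holds uniformly over them. Thus (1) fails with probability o(1) in the block model, even after conditioning on simplicity. By Lemma 9, the same is true for the d-process given 𝒟.

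Since ε is arbitrary, the final graph a.a.s. has between Λⁿ/(ω√n) and ωΛⁿ/√n Hamilton cycles, for any ω → ∞. In particular it is a.a.s. Hamiltonian. ∎
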